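\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,tcolorbox,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\IND}{\mathbbm{1}}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\rem}[1]{\medskip\noindent{\bf Remark.} ({\sc #1.})}

\begin{document}

\title{Gaussian noise is least favorable for estimation and testing under two moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of an arbitrary function of the mean of a random vector, under an arbitrary constraint, when only a bound on the second moments of the data is available. We prove that Gaussian noise is essentially the worst case. Every estimator designed for Gaussian data can be converted into one whose mean squared error, for every distribution and every target, is at most twice that of the original. With a vanishing fraction of additional observations the factor is $1+o(1)$. Every test keeps its error probability up to a factor $8$, at the same sample size. Every deviation bound in a Hilbert norm or in $L_1$ is preserved up to absolute constants.

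The proof uses a linear map from functions of a Gaussian vector to functions of a Poisson sample that preserves expectations and contracts $L_2$ norms. We also show that these results cannot be obtained by simulating Gaussian data.
\end{abstract}

\section{Introduction}

Let $X_1,\ldots,X_N$ be independent copies of a random vector $X$ in $\R^d$ with mean $\mu$ and covariance matrix $\Sigma$. If $X$ is Gaussian and $\Sigma$ is known, the sample reduces to a single vector with distribution $N(\mu,\Sigma/N)$, and inference on $\mu$ is very well understood. A central theme of recent research is that some Gaussian guarantees remain attainable when $X$ has only two moments; see the survey \cite{LM19b}.

For $d=1$ this includes the exact constant in the Gaussian confidence interval, see Catoni \cite{Cat12} and Lee and Valiant \cite{LV21}. For general $d$, Lugosi and Mendelson \cite{LM19a} constructed an estimator, depending only on $\delta\in(0,1/2)$, such that if $N\ge C\log(1/\delta)$, then with probability at least $1-\delta$,
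\begin{equation}\label{eq:LM}
\|\wh\mu_N-\mu\|^2\le C\,\frac{\Tr(\Sigma)+\|\Sigma\|\log(1/\delta)}{N}~.
\end{equation}
In \cite{LM20} they showed that the accuracy can also adapt to the direction. Write $\sigma^2(u)=\inr{\Sigma u,u}$ and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\Sigma$. If, for some $q>2$ and $\kappa$,
\begin{equation}\label{eq:equiv}
\left(\E|\inr{X-\mu,u}|^q\right)^{1/q}\le\kappa\,\sigma(u)\qquad\text{for all }u~,
\end{equation}
then one can achieve, for all unit vectors $u$ simultaneously,
\begin{equation}\label{eq:dir}
\inr{\wh\mu_N-\mu,u}\le\frac{C}{\sqrt N}\bigg(\sigma(u)\sqrt{\log(1/\delta)}+\Big(\sum_{i\ge c\log(1/\delta)}\lambda_i\Big)^{1/2}\bigg)~.
\end{equation}
Bartl and Mendelson \cite{BM25} obtained Gaussian rates uniformly over classes of functions whose $L_2$ metric is known up to a constant. The $\ell_p$ norms are studied by Aden-Ali et al.\ \cite{ACHLZ26}.

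Each of these results recovers one Gaussian guarantee, by a construction made for that purpose. The Gaussian theory contains much more: exact minimax risks over constraint sets, adaptive estimators, detection boundaries, and estimators of nonsmooth functionals. One would like to know whether there is a general principle by which all of it survives heavy tails. We prove such a principle.

Fix a positive definite matrix $\Gamma$ and assume for the moment that
\begin{equation}\label{eq:second}
\E XX^T\preceq\Gamma~.
\end{equation}
We compare the sample with a single observation
\[
Y\sim N(\mu,\Gamma/n)~,\qquad\mu=\E X~,
\]
where $n>0$ plays the role of the Gaussian sample size. Let $\cH$ be a separable Hilbert space.

\begin{tcolorbox}
\begin{theorem}\label{thm:main}
Let $\phi:\R^d\to\cH$ be measurable, with $\E\|\phi(Y)\|^2<\infty$ for at least one value of $\mu$. For every integer $N\ge n$ there is an estimator $\wh\phi_N=\wh\phi_N(X_1,\ldots,X_N)$ such that, for every distribution satisfying \eqref{eq:second} and every $a\in\cH$,
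\[
\E\|\wh\phi_N-a\|^2\le K\,\E\|\phi(Y)-a\|^2~,\qquad K=\min\Big\{2,\ 1+\frac{n}{(N-n)^2}\Big\}~.
\]
\end{theorem}
\end{tcolorbox}

The estimator is explicit and depends only on $\phi,\Gamma,n$ and $N$. The point $a$ may be any function of $\mu$, and the inequality holds for each $\mu$ separately. Hence minimax bounds, Bayes risks and oracle inequalities all transfer.

Although Theorem \ref{thm:main} concerns second moments, it yields exponentially small error probabilities. The reason is that $\phi$ may be the indicator of a rare event. Let $\Theta\subset\R^d$ be any set and let $\theta$ be any map from $\Theta$ to a separable metric space $(\cT,\rho)$. Recall that $\rho$ is of \emph{negative type} if the kernel $e^{-s\rho}$ is positive definite for all $s>0$. Hilbert spaces and the spaces $L_p$, $1\le p\le2$, have this property \cite{Sch38}.

\begin{tcolorbox}
\begin{theorem}\label{thm:conf}
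Let $r>0$ and suppose that a (possibly randomized) estimator $\phi$ satisfies
\[
\PROB\{\rho(\phi(Y),\theta(\mu))>r\}\le\delta\qquad\text{for all }\mu\in\Theta~.
\]
In each case below there is an estimator $\wh\theta_N$ for which the stated bound holds for all distributions with \eqref{eq:second} and $\mu\in\Theta$.
\begin{description}
\item{(a)} If $\cT$ is countable, $\rho$ is the discrete metric, $r<1$ and $N\ge n$, then
$\PROB\{\wh\theta_N\ne\theta(\mu)\}\le8\delta$.
\item{(b)} If $\cT=\R$, $0<\eps\le1$ and $N\ge n$, then
\[
\PROB\{|\wh\theta_N-\theta(\mu)|>(1+\eps)r\}\le176\,\delta/\eps~.
\]
\item{(c)} If $\rho$ is of negative type, $\delta\le2^{-10}$ and $N\ge40\lceil n\rceil$, then
\[
\PROB\{\rho(\wh\theta_N,\theta(\mu))>100\,r\}\le\delta~.
\]
\end{description}
\end{theorem}
\end{tcolorbox}

Part (a) covers every testing problem, with composite hypotheses and with any number of them. In (a) and (b) no observations are lost.

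Condition \eqref{eq:second} restricts the size of $\mu$. In the usual setting of \eqref{eq:LM}, only the covariance is bounded. That case reduces to \eqref{eq:second} at a negligible cost once $N$ is large compared with the effective dimension.

\begin{theorem}\label{thm:cov}
Let $\Gamma$ be given and replace \eqref{eq:second} by $\Cov(X)\preceq\Gamma$, with no restriction on $\mu$. Let $0<\eps<1/4$ and $0<\delta_0<1/2$, and assume that
\[
N\ge C\eps^{-3}\left(\Tr(\Gamma^{-1}\Cov(X))+\log(1/\delta_0)\right),\qquad n\le(1-3\eps)N~,
\]
where $C$ is an absolute constant. Then there are estimators for which, conditionally on an event of probability at least $1-\delta_0$, the bound of Theorem \ref{thm:main} holds with $K=1+\eps$, and so do the bounds (a) and (b) of Theorem \ref{thm:conf}. The same is true of (c) if $N\ge C\lceil n\rceil$.
\end{theorem}

The trace is at most $d$, and for $\Gamma=\|\Sigma\|I$ it is the effective rank. Some lower bound on $N$ is necessary, see Appendix \ref{app:small}. Under assumption \eqref{eq:equiv} of \cite{LM20}, the matrix $\Gamma$ need not be supplied either (Corollary \ref{cor:unknown}).

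Here are three consequences.

\medskip\noindent{\bf Exact minimax risks.}
Let $\Theta$ be any subset of $\{\mu:\|\Sigma^{-1/2}\mu\|^2\le\eps\}$ and let $\theta:\Theta\to\cH$. Denote by $R(n)$ the minimax mean squared error for $\theta(\mu)$ given an observation from $N(\mu,\Sigma/n)$. Let $R_N^*$ be the minimax mean squared error over all distributions with mean in $\Theta$ and covariance at most $\Sigma$. Theorem \ref{thm:main} with $\Gamma=(1+\eps)\Sigma$ gives, for $N\ge2$,
\[
R(N)\le R^*_N\le(1+N^{-1/3})\,R\Big(\frac{N-N^{2/3}}{1+\eps}\Big)~.
\]
Thus, when $\eps\to0$, sharp Gaussian constants remain valid under two moments, provided they are insensitive to a $1+o(1)$ change of the noise level. Examples are those for ellipsoids, for sparse vectors and for the $\ell_1$ functional (see \cite{Joh19,CL11}).

\medskip\noindent{\bf Signal detection.}
For Gaussian data, the statistic $\|Y\|^2$ distinguishes $\mu=0$ from
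\[
\|\mu\|^2\ge\frac CN\left(\sqrt{\Tr(\Gamma^2)\log(1/\delta)}+\|\Gamma\|\log(1/\delta)\right)
\]
with error probability $\delta$; this follows from the chi-square bounds of \cite{LaM00}. The same separation therefore suffices under \eqref{eq:second}. It also suffices under $\Cov(X)\preceq\Gamma$ when $N\ge C(d+\log(1/\delta))$. A majority vote over blocks gives only $\sqrt{\Tr(\Gamma^2)}\log(1/\delta)$ in the first term.

\medskip\noindent{\bf Other models.}
In random design regression with $\E ZZ^T=I$ and $\E[W^2|Z]\le b^2$, the coefficient vector of the best linear predictor of $W$ is the mean of $X=WZ$, and \eqref{eq:second} holds with $\Gamma=b^2I$. For a distribution $p$ on $\{1,\ldots,d\}$ with $p_j\le g_j$, take $X=e_j$ with probability $p_j$ and $\Gamma=\mathrm{diag}(g)$. In the sense of Theorems \ref{thm:main} and \ref{thm:conf}, both models are no harder than the Gaussian sequence model, for every $d$ and $N$. Asymptotic equivalence theory \cite{Nus96} gives two-sided comparisons, but it requires smoothness.

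\medskip
One might guess that the theorems are proved by turning the sample into an approximately Gaussian vector and applying $\phi$ to it. This is impossible, because no single estimator has even roughly Gaussian one-dimensional marginals.

\begin{proposition}\label{prop:no}
Let $d\ge400$ and $N\ge\sqrt d$. For every (possibly randomized) estimator $\wh\mu_N$ there are a distribution with $\E XX^T=I$ and a unit vector $u$ such that
\[
\PROB\Big\{|\inr{\wh\mu_N-\mu,u}|>\frac{d^{1/4}}{20\sqrt N}\Big\}>\frac1{16d}~.
\]
\end{proposition}

For Gaussian data the corresponding error is of order $\sqrt{\log d/N}$. So a dimension-dependent term such as the second one in \eqref{eq:dir} is unavoidable under two moments, even for one fixed direction that is not revealed to the statistician. The proof is in Appendix \ref{app:no}.

Our operator has several precursors. On polynomials, it replaces Hermite polynomials by $U$-statistics with the same mean. Both kinds of unbiased estimators are standard in functional estimation, see Cai and Low \cite{CL11} and Wu and Yang \cite{WY16}, as is Poissonization. The variance computation reflects the common Fock space structure of Gaussian and Poisson chaos, see Last and Penrose \cite{LP17}. The closest comparisons of experiments that we know are those of Teh and Polyanskiy \cite{TP23}, for scalar Poisson and Gaussian channels, and of Kunisky \cite{Kun21}, for low-degree likelihood ratios in certain exponential families. What is new here, to our knowledge, is that a single operator is a contraction for all distributions satisfying \eqref{eq:second} at once, together with the resulting comparison of risks.

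Section \ref{sec:op} introduces the operator and proves Theorem \ref{thm:main}. Theorem \ref{thm:conf} is proved in Sections \ref{sec:tests} and \ref{sec:lists}. Section \ref{sec:cov} deals with arbitrary means and unknown covariance.

\rem{scope}
Up to a constant, \eqref{eq:dir} is a bound in a Hilbert norm, so it is a guarantee of the kind covered by Theorem \ref{thm:conf}(c). However, \eqref{eq:dir} does not use knowledge of $\Sigma$ even when $N<d$, and in that regime our results do not replace it. We do not know whether (c) holds for all metrics.

\rem{computation}
The estimators involve derivatives of order up to $N$, and we make no claim about computational efficiency.

\section{A contraction from Gaussian vectors to Poisson samples}\label{sec:op}

We first change coordinates. Put
\[
x_j=n^{-1/2}\Gamma^{-1/2}X_j~,\qquad m=n^{1/2}\Gamma^{-1/2}\mu~,
\]
and replace $Y$ by $n^{1/2}\Gamma^{-1/2}Y$, adjusting $\phi$ accordingly. In this section, therefore, $Y=m+G$ with $G$ standard Gaussian, and
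\begin{equation}\label{eq:norm}
n\,\E x_1=m~,\qquad S:=n\,\E x_1x_1^T\preceq I~.
\end{equation}
Let $\gamma_m$ denote the law of $Y$.

\begin{tcolorbox}
\begin{definition}
Let $\phi\in L_2(\gamma_m;\cH)$ for some $m$, and set $F(z)=\E\phi(z+G)$. For $k\ge0$ and $x_1,\ldots,x_k\in\R^d$, define
\[
T\phi(x_1,\ldots,x_k)=\Big[\prod_{j=1}^k(1+\partial_{x_j})F\Big](0)~,
\]
where $\partial_x$ is the derivative in the direction $x$.
\end{definition}
\end{tcolorbox}

To see that this makes sense, write
\[
F(z)=\int\phi(y)\,e^{\inr{z-m,y-m}-\|z-m\|^2/2}\,d\gamma_m(y)~.
\]
The $z$-derivatives of the exponential belong to $L_2(\gamma_m)$, locally uniformly in $z$. Hence $F$ is smooth and, for fixed $x_1,\ldots,x_k$, the map $\phi\mapsto T\phi(x_1,\ldots,x_k)$ is linear and continuous on $L_2(\gamma_m;\cH)$. The definition itself does not involve $m$. The operator $T$ fixes constants and commutes with bounded linear maps between Hilbert spaces.

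For example, $\phi(y)=y$ is mapped to $\sum_jx_j$, and $\phi(y)=\|y\|^2-d$ is mapped to $\sum_{i\ne j}\inr{x_i,x_j}$. The image of an indicator function may take values outside $[0,1]$.

Let $M$ be a Poisson random variable with mean $n$, independent of an infinite sequence of observations. We abbreviate $T\phi=T\phi(x_1,\ldots,x_M)$.

\begin{proposition}\label{prop:contr}
Under \eqref{eq:norm}, for every $\phi\in L_2(\gamma_m;\cH)$,
\[
\E\,T\phi=\E\phi(Y)\qquad\text{and}\qquad\E\|T\phi\|^2\le\E\|\phi(Y)\|^2~.
\]
\end{proposition}

\begin{proof}
Expanding in an orthonormal basis of $\cH$, we may assume that $\cH=\R$.

For $v\in\R^d$, let $f_v(y)=e^{\inr{v,y}-\|v\|^2/2}$. The corresponding function $F$ is $e^{\inr{v,z}}$, and so
\[
Tf_v=\prod_{j=1}^M(1+\inr{v,x_j})~.
\]
For integrable $h$ one has $\E\prod_{j\le M}h(x_j)=\exp(n(\E h(x_1)-1))$. By \eqref{eq:norm}, it follows that
\[
\E\,[Tf_v\,Tf_w]=e^{\inr{v+w,m}+\inr{Sv,w}}~,\qquad\text{while}\qquad
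\E\,[f_v(Y)f_w(Y)]=e^{\inr{v+w,m}+\inr{v,w}}~.
\]
Taking $w=0$ shows that $Tf_v$ and $f_v(Y)$ have the same mean.

Now let $\phi=\sum_ic_if_{v_i}$ be a finite linear combination, and put
\[
\tau_k=\sum_ic_ie^{\inr{v_i,m}}v_i^{\otimes k}\in(\R^d)^{\otimes k}~.
\]
Expanding $e^{\inr{Sv,w}}$ and $e^{\inr{v,w}}$ in power series gives
\[
\E(T\phi)^2=\sum_{k\ge0}\frac{\inr{S^{\otimes k}\tau_k,\tau_k}}{k!}\le\sum_{k\ge0}\frac{\inr{\tau_k,\tau_k}}{k!}=\E\phi(Y)^2~,
\]
since $0\preceq S^{\otimes k}\preceq I$.

Such combinations are dense in $L_2(\gamma_m)$, by the uniqueness theorem for Laplace transforms. Given $\phi\in L_2(\gamma_m)$, choose a sequence $\phi_i$ of them converging to $\phi$. By the last display, $T\phi_i$ is a Cauchy sequence in $L_2$. By the continuity noted above, it converges pointwise to $T\phi$. Hence it converges to $T\phi$ in $L_2$, and both claims pass to the limit.
\end{proof}

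\noindent{\bf Proof of Theorem \ref{thm:main}.}
Define
\begin{equation}\label{eq:est}
\wh\phi_N=\sum_{k=0}^N\PROB\{M=k\,|\,M\le N\}\;T\phi(x_1,\ldots,x_k)~.
\end{equation}
Fix a distribution and $a\in\cH$. We may assume that $\phi\in L_2(\gamma_m;\cH)$, as otherwise there is nothing to prove. Since $T\phi-a=T(\phi-a)$, Jensen's inequality and Proposition \ref{prop:contr} give
\[
\E\|\wh\phi_N-a\|^2\le\E\left[\|T(\phi-a)\|^2\,\big|\,M\le N\right]\le\frac{\E\|\phi(Y)-a\|^2}{\PROB\{M\le N\}}~.
\]
A Poisson variable with integer mean $N$ has median $N$, so $n\le N$ implies $\PROB\{M\le N\}\ge1/2$. Also, by Cantelli's inequality, $\PROB\{M>N\}\le n/(n+(N-n)^2)$. Together these give the stated value of $K$.
\qed

\rem{information}
Take two priors on the set of distributions satisfying \eqref{eq:second}. Recall that $1+\chi^2(Q_1\|Q_0)=\sup_\phi(2\E_1\phi-\E_0\phi^2)$. By Proposition \ref{prop:contr}, the $\chi^2$ divergence between the two mixture laws of the Poisson sample is at least that between the two mixture laws of $Y$. This is the $\chi^2$ form of the ``less noisy'' order of channels, see \cite{MP18}.

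\section{Tests and real-valued functionals}\label{sec:tests}

We return to the original coordinates. In this section and the next, the assumption of Theorem \ref{thm:conf} is in force. We fix a distribution with \eqref{eq:second} and $\mu\in\Theta$, and write $\theta=\theta(\mu)$.

For a bounded measurable $f:\cT\to\cH$, let $\wh f$ be the estimator \eqref{eq:est} associated with the function $y\mapsto\E[f(\phi(Y))\,|\,Y=y]$, computed from at least $n$ observations. The conditional expectation only removes the randomization of $\phi$. By Theorem \ref{thm:main} and Jensen's inequality,
\begin{equation}\label{eq:two}
\E\|\wh f-a\|^2\le2\,\E\|f(\phi(Y))-a\|^2\qquad\text{for all }a\in\cH~.
\end{equation}
Say that a Borel set $E\subset\cT$ is \emph{accepted} if $\wh{\IND_E}>1/2$.

\begin{lemma}\label{lem:test}
For every Borel set $E\subset\cT$,
\begin{align*}
\PROB\{E\text{ is accepted}\}&\le8\,\PROB\{\phi(Y)\in E\}~,\\
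\PROB\{E\text{ is not accepted}\}&\le8\,\PROB\{\phi(Y)\notin E\}~.
\end{align*}
\end{lemma}

\begin{proof}
Apply \eqref{eq:two} with $a=0$ and with $a=1$, followed by Markov's inequality.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:conf}(a).}
Let $f(c)=e_c$ be the standard basis vector of $\ell_2(\cT)$. By \eqref{eq:two}, $\E\|\wh f-e_\theta\|^2\le4\delta$. So $\|\wh f-e_\theta\|^2<1/2$ with probability at least $1-8\delta$. At most one $c$ satisfies $\|\wh f-e_c\|^2<1/2$, and we return this $c$ if it exists.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:conf}(b).}
By scaling, assume that $r=1$. Below, $s$ ranges over the grid $\eps\mathbb Z$. Consider the following events.
\begin{description}
\item{(i)} The interval $[s-2,s+2]$ is accepted for the grid point $s$ nearest to $\theta$.
\item{(ii)} No interval $[s-2,s+2]$ with $|s-\theta|>3$ is accepted.
\item{(iii)} The ray $(s,\infty)$ is accepted for every $s\in[\theta-8,\theta-1)$, and for no $s\in[\theta+1,\theta+8]$.
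\end{description}
By Lemma \ref{lem:test}, (i) fails with probability at most $8\delta$. The point $\phi(Y)$ lies in none of the intervals in (ii) when $|\phi(Y)-\theta|\le1$, and it always lies in at most $5/\eps$ of them. Summing the bound of Lemma \ref{lem:test} over $s$, we see that (ii) fails with probability at most $40\delta/\eps$. Event (iii) involves at most $16/\eps$ grid points, so it fails with probability at most $128\delta/\eps$.

Let $s_0$ be the first grid point, in a fixed enumeration, for which $[s_0-2,s_0+2]$ is accepted. Let $\wh\theta_N$ be the smallest grid point $s\ge s_0-5$ for which $(s,\infty)$ is not accepted. If either point does not exist, return $0$.

On (i) and (ii), $s_0$ exists and $s_0-5\in[\theta-8,\theta-2]$. Then (iii) gives $\theta-1\le\wh\theta_N\le\theta+1+\eps$.
\qed

\section{Short lists and high confidence}\label{sec:lists}

The argument above uses a union bound over a neighborhood of $\theta$, which is too costly in high dimension. Instead, we use part of the data to produce a list of candidates whose length is polynomial in $1/\delta$, regardless of the size of $\cT$. Lemma \ref{lem:test} then selects among them.

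Assume that $\rho$ is of negative type, $\delta\le2^{-10}$ and, by scaling, $r=1$. Put $\ell=\lceil\log(1/\delta)\rceil$. Then $\ell\ge7$ and $e^{6\ell}\le\delta^{-7}$.

\begin{lemma}\label{lem:kernel}
There are a number $B\le9^\ell$ and continuous maps $U,V$ from $\cT$ to a separable Hilbert space such that, for all $y,c,c'\in\cT$,
\begin{description}
\item{(1)} $\|U(y)\|^2=\|V(c)\|^2=B$;
\item{(2)} $0\le\inr{U(y),V(c)}\le1$, and $\inr{U(y),V(c)}\ge1-\delta$ if $\rho(y,c)\le1$;
\item{(3)} $\inr{V(c),V(c')}\le Be^{-\ell\rho(c,c')/16}$.
\end{description}
\end{lemma}

\begin{proof}
For $w\in[0,1]$, let
\[
\psi(w)=\PROB\{\mathrm{Bin}(2\ell,w)\ge\ell\}=\sum_{j=\ell}^{2\ell}\binom{2\ell}{j}w^j(1-w)^{2\ell-j}=\sum_{j=\ell}^{2\ell}a_jw^j~.
\]
Then $B:=\sum_j|a_j|\le\sum_j\binom{2\ell}j2^{2\ell-j}\le9^\ell$. If $w\ge15/16$, then
\[
1-\psi(w)\le\binom{2\ell}{\ell}(1-w)^\ell\le4^{-\ell}\le\delta~.
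\]
Since $\rho$ is of negative type, there are continuous maps $\Phi_j$ into unit spheres of separable Hilbert spaces with $\inr{\Phi_j(y),\Phi_j(c)}=e^{-j\rho(y,c)/16}$. Set
\[
U(y)=\big(|a_j|^{1/2}\Phi_j(y)\big)_{j=\ell}^{2\ell}~,\qquad V(c)=\big(\mathrm{sgn}(a_j)|a_j|^{1/2}\Phi_j(c)\big)_{j=\ell}^{2\ell}~.
\]
Property (1) is clear. Property (2) holds because $\inr{U(y),V(c)}=\psi(e^{-\rho(y,c)/16})$. Property (3) holds because only indices $j\ge\ell$ occur.
\end{proof}

\begin{lemma}\label{lem:list}
From $\lceil n\rceil$ observations one can compute a list of at most $\delta^{-7}$ points of $\cT$ which, with probability at least $1-11\delta$, contains a point within distance $97$ of $\theta$.
\end{lemma}

\begin{proof}
Let $Z=\wh U$. If $\|Z\|^2>B/\delta$, return the empty list. Otherwise, run through a fixed dense sequence in $\cT$. Keep a point $c$ if $\inr{Z,V(c)}>1/2$ and $c$ is at distance greater than $96$ from all points kept before.

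Suppose that $c_1,\ldots,c_L$ are kept. By the Cauchy--Schwarz inequality and properties (1) and (3),
\[
\frac{L^2}4\le\|Z\|^2\Big\|\sum_{i=1}^LV(c_i)\Big\|^2\le\frac{B^2}\delta\left(L+L^2e^{-6\ell}\right)~.
\]
Here $B^2/\delta\le(81e)^\ell\le e^{5.4\ell}$, and $e^{-0.6\ell}\le1/8$. Thus $L\le8e^{5.4\ell}\le e^{6\ell}\le\delta^{-7}$.

By \eqref{eq:two}, $\E\|Z\|^2\le2B$, so $\|Z\|^2\le B/\delta$ with probability at least $1-2\delta$. The construction \eqref{eq:est} commutes with linear functionals. Hence $\inr{Z,V(\theta)}=\wh f$ for the real function $f=\inr{U(\cdot),V(\theta)}$. By \eqref{eq:two} and property (2),
\[
\E\left(\inr{Z,V(\theta)}-1\right)^2\le2(\delta+\delta^2)~.
\]
Therefore $\inr{Z,V(\theta)}>1/2$ with probability at least $1-9\delta$.

On both events, by continuity, some point $c$ of the dense sequence satisfies $\rho(c,\theta)\le1$ and $\inr{Z,V(c)}>1/2$. Either $c$ is kept, or it is within distance $96$ of a point that is kept.
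\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:conf}(c).}
Form $39$ disjoint blocks of $\lceil n\rceil$ observations. Apply Lemma \ref{lem:list} to each of the first two blocks and merge the lists. This gives at most $2\delta^{-7}$ candidates. With probability at least $1-(11\delta)^2\ge1-\delta/2$, one of them is within distance $97$ of $\theta$.

Condition on these two blocks. For a candidate $c$, let $E_c$ be the closed ball of radius $98$ around $c$. Call $c$ a \emph{winner} if $E_c$ is accepted in a majority of the remaining $37$ blocks. By Lemma \ref{lem:test}, in each block:
\begin{itemize}
\item if $\rho(c,\theta)\le97$, then $E_c$ is accepted with probability at least $1-8\delta$;
\item if $\rho(c,\theta)>99$, then $E_c$ is accepted with probability at most $8\delta$.
\end{itemize}
Since $32\delta\le\sqrt\delta$, in either case the majority errs with probability at most
\[
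2^{37}(8\delta)^{37/2}=(32\delta)^{37/2}\le\delta^9~.
\]
By the union bound, with probability at least $1-2\delta^2\ge1-\delta/2$ it errs for no candidate. On both events there is a winner, and every winner is within distance $99$ of $\theta$. Let $\wh\theta_N$ be the first winner, or a fixed point of $\cT$ if there is none.
\qed

\section{Arbitrary means and unknown covariance}\label{sec:cov}

We now remove the restriction on $\mu$ by centering the data at a preliminary estimate.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:cov}.}
Take the first $\lceil\eps N/2\rceil\le\eps N$ observations and apply the estimator of \eqref{eq:LM}, with confidence parameter $\delta_0$, to the vectors $\Gamma^{-1/2}X_i$. Their covariance has norm at most $1$ and trace $\Tr(\Gamma^{-1}\Cov(X))$. If $C$ is large enough, this gives a point $\mu_0$ such that, with probability at least $1-\delta_0$,
\[
\|\Gamma^{-1/2}(\mu_0-\mu)\|^2\le\eps~.
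\]
Condition on these observations and assume that this event holds. A new observation then satisfies
\[
\E(X-\mu_0)(X-\mu_0)^T=\Cov(X)+(\mu-\mu_0)(\mu-\mu_0)^T\preceq(1+\eps)\Gamma~.
\]

Apply Theorems \ref{thm:main} and \ref{thm:conf} to the remaining $N'\ge(1-\eps)N$ vectors $X_i-\mu_0$. Use the procedure $\phi(\cdot+\mu_0)$, the correspondingly translated $\Theta$ and $\theta$, the matrix $(1+\eps)\Gamma$, and $n'=(1+\eps)n$. The Gaussian noise still has covariance $\Gamma/n$. Since $n'\le(1-2\eps)N$, we have $N'-n'\ge\eps N$, and so $K\le1+1/(\eps^2N)\le1+\eps$. If $N\ge C\lceil n\rceil$, then also $N'\ge40\lceil n'\rceil$.
\qed

\medskip
Finally, fix $\Theta$, $\theta$, a metric $\rho$ of negative type, and $\delta\le2^{-10}$. Let $r^*(\Lambda)$ be the infimum of the radii $r$ that a randomized estimator can achieve with confidence $1-\delta$, uniformly over $\mu\in\Theta$, from one observation with law $N(\mu,\Lambda)$. As one can always add noise, $r^*$ is increasing in $\Lambda$. A Gaussian sample requires the radius $r^*(\Sigma/N)$. Under the assumption of \cite{LM20}, essentially the same radius is attained without knowledge of $\Sigma$.

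\begin{corollary}\label{cor:unknown}
For $q>2$ and $\kappa\ge1$ there is a constant $C=C(q,\kappa)$ with the following property. Let $r_0>0$ and $N\ge C(d+\log(1/\delta))$. There is an estimator such that, for every distribution with \eqref{eq:equiv}, mean in $\Theta$ and nonsingular covariance $\Sigma$, with probability at least $1-3\delta$,
\[
\rho(\wh\theta_N,\theta(\mu))\le200\max\{r^*(C\Sigma/N),\,r_0\}~.
\]
\end{corollary}

\begin{proof}
Split the sample into three parts of equal size, up to rounding. As in \cite{LM20}, we begin by estimating all directional variances up to a constant factor. Empirical quantiles suffice here.

Let $X'$ be an independent copy of $X$ and $\xi=\inr{X-X',u}$. Then $\E\xi^2=2\sigma^2(u)$ and $\|\xi\|_{L_q}\le2\kappa\sigma(u)$. With $p=(4\kappa^2)^{-q/(q-2)}$, the inequalities of H\"older and Chebyshev give
\[
\PROB\{|\xi|\ge\sigma(u)\}\ge p~,\qquad\PROB\{|\xi|>\sqrt{8/p}\,\sigma(u)\}\le p/4~.
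\]
Form $N_1$ independent differences from the first part, and let $s(u)$ be the $\lceil pN_1/2\rceil$-th largest of the corresponding values of $|\xi|$. Complements of slabs have {\sc vc} dimension $O(d)$. By the Vapnik--Chervonenkis inequality, with probability at least $1-\delta$ all their empirical frequencies are within $p/8$ of their probabilities. On this event,
\[
\sigma^2(u)\le s^2(u)\le(8/p)\,\sigma^2(u)\qquad\text{for all }u~.
\]
Choose a symmetric matrix $A$ with rational entries such that $s^2(u)\le\inr{Au,u}\le(32/p)s^2(u)$ for all $u$. Any rational approximation of $(16/p)\Sigma$ that is close enough qualifies. Then $\Sigma\preceq A\preceq(256/p^2)\Sigma$.

From the second part, as in the proof of Theorem \ref{thm:cov}, we obtain $\mu_0$ such that $\E(X-\mu_0)(X-\mu_0)^T\preceq2A$, with probability at least $1-\delta$.

To the third part, centered at $\mu_0$, apply Theorem \ref{thm:conf}(c) with $\Gamma=2A$ and $n=\lfloor N/120\rfloor$. Use a Gaussian procedure with radius $2\max\{r^*(2A/n),r_0\}$. Since $2A/n\preceq C\Sigma/N$, the claim follows.
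\end{proof}

\appendix
\section{Appendix: lower bounds}

\subsection{Proof of Proposition \ref{prop:no}}\label{app:no}

Let $L=\sqrt N\,d^{1/4}$, so that $L^2\ge d$. For $\omega\in\{-1,1\}^d$, let $X$ equal $L\omega_je_j$ with probability $L^{-2}$ for each $j\le d$, and let $X=0$ otherwise. Then $\E XX^T=I$ and $\mu=\omega/L$. Put
\[
\Delta=\frac{d^{1/4}}{20\sqrt N}=\frac{\sqrt d}{20L}\ge\frac1L~.
\]
Suppose that $\PROB\{|\inr{\wh\mu_N-\mu,u}|>\Delta\}\le1/(16d)$ for every $\omega$ and every unit vector $u$. Choose $\omega$ uniformly at random, and let $J$ be the set of coordinates that are nonzero in at least one observation. We use three facts.
\begin{itemize}
\item By the union bound over the directions $e_j$, with probability at least $15/16$ we have $|\inr{\wh\mu_N,e_j}|\le\Delta+1/L\le2\Delta$ for all $j$.
\item Since $\E|J|\le Nd/L^2=\sqrt d$, we have $|J|\le8\sqrt d$ with probability at least $7/8$.
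\item Given the data, the signs $\omega_j$, $j\notin J$, are independent and symmetric. So $\sum_{j\notin J}\omega_j\inr{\wh\mu_N,e_j}\le0$ with probability at least $1/2$.
\end{itemize}
All three events hold with probability at least $5/16$. In that case the unit vector $u=\omega/\sqrt d$ satisfies $\inr{\wh\mu_N,u}\le16\Delta$, while $\inr{\mu,u}=20\Delta$. Hence, for some $\omega$, the error in the direction $\omega/\sqrt d$ exceeds $\Delta$ with probability at least $5/16$. This is a contradiction.
\qed

\subsection{Theorem \ref{thm:cov} requires a lower bound on the sample size}\label{app:small}

Fix $N$, let $d\to\infty$, and put $b=d^{1/(4N)}$ and $p=1/(1+b^2)$. Consider testing $\mu=0$ against $\mu\in\{be_1,\ldots,be_d\}$. For Gaussian data with identity covariance the error probability tends to zero, because $b/\sqrt{\log d}\to\infty$.

Now, under the null hypothesis, let $X$ have independent coordinates that equal $b$ with probability $p$ and $-1/b$ otherwise. Then $\mu=0$ and $\Cov(X)=I$. Under the $j$-th alternative, replace the $j$-th coordinate by the constant $b$, so that $\mu=be_j$ and $\Cov(X)\preceq I$.

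The likelihood ratio of the uniform mixture of the alternatives is $W/(dp^N)$, where $W$ is the number of coordinates that equal $b$ in all $N$ observations. Under the null hypothesis, $W$ is binomial with mean $dp^N\to\infty$, so the ratio tends to $1$ in $L_2$. Thus no test is asymptotically better than guessing.

\end{document}
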